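# Monochromatic triangles and distances in arbitrary colourings of the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Erdős, Graham, Montgomery, Rothschild, Spencer and Straus that every two-colouring of the plane contains a monochromatic congruent copy of every non-equilateral triangle. We also prove that in every finite colouring of the plane, one colour class realises all sufficiently large real distances. This determines exactly which distance graphs on the plane have finite chromatic number, and disproves a conjecture of Bukh. No measurability is assumed.

## 1. Introduction

A *colouring* is an arbitrary function. A *triangle* is a set of three distinct points, possibly collinear. We identify the plane with $\mathbb C$ and write $\mathbb T$ for the unit circle, with its uniform probability measure.

### Triangles

Colour the plane by alternating half-open strips of width $\sqrt3\,a/2$. Then no equilateral triangle of side $a$ is monochromatic. Erdős, Graham, Montgomery, Rothschild, Spencer and Straus [9, 10] conjectured that equilateral triangles are the only ones a two-colouring can avoid.

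They proved this for several special families of triangles. Shader [17] proved it for right triangles, and Currier, Moore and Yip [4] for three equally spaced collinear points. For restricted colourings more is known. Jelínek, Kynčl, Stolař and Valla [13] treated polygonal colourings and partitions into an open and a closed set. Shkredov [18] treated measurable colourings, for triangles satisfying a Bessel function inequality. We prove the full conjecture.

**Theorem 1.** *Every two-colouring of the plane contains a monochromatic congruent copy of every non-equilateral triangle. The copy can be obtained by a translation and a rotation. The colouring also contains monochromatic equilateral triangles of all side lengths, with at most one exception.*

### Distances

For nonempty $D\subset(0,\infty)$, let $\chi_D$ be the chromatic number of the graph joining points of the plane whose distance lies in $D$. Davies [5] proved that $\chi_D$ is infinite when $D$ is the set of odd integers. Davies, McCarty and Pilipczuk [7] did the same for primes and for values of integer polynomials.

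Furstenberg, Katznelson and Weiss [11] showed that a finite *measurable* colouring realises all large distances monochromatically. For arbitrary colourings of $\mathbb R^4$, Davies [6] obtained all large distances with rational square. In the opposite direction, Bukh [2] conjectured that $\chi_D$ is finite whenever $D$ is algebraically independent.

**Theorem 2.** *In every finite colouring of the plane, some colour class realises all sufficiently large and all sufficiently small distances. Consequently, $\chi_D$ is finite if and only if $\inf D>0$ and $\sup D<\infty$.*

The set $\{e^{\sqrt p}:p\text{ prime}\}$ is unbounded, and it is algebraically independent by the Lindemann–Weierstrass theorem. So Bukh's conjecture is false.

Behind both theorems is an automatic continuity result. Let $J_0(t)=\int_{\mathbb T}e^{it\operatorname{Re}u}\,du$ be the Bessel function.

**Theorem 3.** *Let $\phi$ be a radial positive definite function on the plane, not assumed measurable. There is a positive measure $m$ on $[0,\infty)$, of mass at most $\phi(0)$, such that*
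$$\phi(z)=\int J_0(t|z|)\,dm(t)\qquad\text{for all }z\ne0 .$$

For measurable $\phi$ this is a theorem of Crum [3].

### Relation to earlier methods

In its proof that the plane is not five-colourable, OpenAI [16, Theorem 2.3] established a rigidity theorem for rotation-invariant measures on the dual of the field of algebraic numbers. The statement is reproduced and applied in [12, 14]. It gives Theorem 3 at algebraic points (see [12]), and hence Theorem 2 for algebraic distances. We take from [16] the formulation of rigidity, the use of ergodic theory on the rotation group, and the passage to a measurable colouring in Lemma 11.

There are two new ingredients.

* Theorem 4 proves rigidity for fields containing arbitrary transcendental numbers. The proof uses Weyl differencing and the reflection of a root of a polynomial in the unit circle. It does not use the algebraic case, and it avoids the transfinite induction of [16].
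* Proposition 10 shows that the apex angles of isosceles triangles avoided by a measurable two-colouring satisfy an exact arithmetic condition. This is the main step towards Theorem 1, which to our knowledge is new even for measurable colourings.

The proofs use only textbook analysis and ergodic theory, together with a few tabulated values of $J_0$.

## 2. Rigidity

### 2.1 Set-up

Call a subfield $E\subset\mathbb C$ *admissible* if it is countable, algebraically closed and stable under complex conjugation. Every countable subset of $\mathbb C$ lies in an admissible field.

Fix such a field and put $K=E\cap\mathbb T$. The group $K$ is divisible and dense in $\mathbb T$. If $z\in E\setminus\{0\}$, then $|z|\in E$ and $z/|z|\in K$. So $K$-invariant functions on $E$ are radial.

Let $\widehat E$ be the compact metrisable dual of the discrete group $(E,+)$. Put $e_z(\gamma)=\gamma(z)$, and write $\hat\sigma(z)=\int e_z\,d\sigma$ for a finite positive measure $\sigma$ on $\widehat E$. The group $K$ acts on $\widehat E$ by $(u\gamma)(z)=\gamma(uz)$. We write $R_uf(\gamma)=f(u\gamma)$, so that $R_ue_z=e_{uz}$.

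The characters $z\mapsto e^{i\operatorname{Re}(\bar\xi z)}$, for $\xi\in\mathbb C$, form a $\sigma$-compact $K$-invariant subgroup $\mathcal C\subset\widehat E$. We will use the following fact.

**(B)** *The measure $\sigma$ is carried by $\mathcal C$ if and only if $\hat\sigma$ is continuous at $0$ in the Euclidean topology of $E$.*

One direction is dominated convergence. For the other, a positive definite function continuous at $0$ is uniformly continuous, so it extends to $\mathbb C$. Now apply Bochner's theorem on $\mathbb C$ and the uniqueness of Fourier transforms on $\widehat E$.

Following [16], call a probability measure $\nu$ on $\widehat E$ *wild* if it is $K$-invariant and $\nu(\mathcal C)=0$. Its transform is radial, and is real because $-1\in K$.

**Theorem 4.** *If $E$ is admissible and $\nu$ is wild, then $\hat\nu(z)=0$ for all $z\in E\setminus\{0\}$.*

Fix a Følner sequence $(F_N)$ in $K$. Let $M_u$ denote the limit of the averages over $u\in F_N$ along a fixed nonprincipal ultrafilter. This is an invariant mean on bounded functions on $K$. We apply it in the weak sense to bounded families in a Hilbert space. Three standard facts will be needed.

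First, for any unitary representation $R$ of $K$ and any integer $j\ge1$,
$$M_u R_{u^j}f=\Pi f, \tag{1}$$
where $\Pi$ is the projection onto the invariant vectors. This is the mean ergodic theorem: since $K$ is divisible, $u\mapsto R_{u^j}$ has the same invariant vectors as $R$.

Second, if $\tau$ is a finite positive measure on $\widehat K$, dominated convergence along $(F_N)$ gives
$$M_h\int\psi(h)\,d\tau(\psi)=\tau(\{1\}). \tag{2}$$

Third, every bounded family $(v_u)$ satisfies van der Corput's inequality
$$\|M_uv_u\|^2\le M_hM_u\langle v_{hu},v_u\rangle. \tag{3}$$
Indeed, $\beta(h)=M_u\langle v_{hu},v_u\rangle$ is positive definite, so it is the transform of a measure $\tau$ on $\widehat K$. Invariance and Cauchy–Schwarz bound the left side of (3) by $|F_N|^{-2}\sum_{h,h'\in F_N}\beta(h/h')$. This tends to $\tau(\{1\})=M_h\beta(h)$.

### 2.2 Four lemmas

The first lemma uses a convexity argument in the style of de Leeuw and Glicksberg [8].

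**Lemma 5.** *If $\nu$ is wild and $V\subset\mathbb C$ is nonempty and open, then $\inf_{V\cap E}\hat\nu\le0$.*

*Proof.* Let $Q_\varepsilon\subset L^2(\nu)$ be the closed convex hull of $\{e_w:w\in E,\ |w|<\varepsilon\}$. Let $v_\varepsilon$ be its element of least norm. As $\varepsilon\downarrow0$, the norms $d_\varepsilon=\|v_\varepsilon\|$ increase to some $d\le1$. By the parallelogram law, any $f,f'\in Q_\varepsilon$ of norm at most $d$ satisfy
$$\|f-f'\|^2\le4(d^2-d_\varepsilon^2).$$
Hence $v_\varepsilon$ converges to some $v\in\bigcap_\varepsilon Q_\varepsilon$ of norm $d$.

If $|w|<\varepsilon$, then $e_wv\in Q_\varepsilon$, because $v\in Q_{\varepsilon-|w|}$. The same inequality therefore shows that $\|e_wv-v\|\to0$ as $w\to0$. By (B), the measure $|v|^2\nu$ is carried by $\mathcal C$, so $v=0$. Thus $0\in Q_\varepsilon$ for every $\varepsilon$.

Suppose that $\hat\nu\ge c>0$ on $V\cap E$. Choose $z\in E$ and $\varepsilon>0$ such that $V$ contains the disc of radius $\varepsilon$ about $z$. Then $\int e_zf\,d\nu\ge c$ for all $f\in Q_\varepsilon$. This fails for $f=0$. ∎

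For a bounded function $\phi$ on $E$, define
$$\Delta\phi(z)=M_h\,\phi((h-1)z).$$

**Lemma 6.** *If $\nu$ is wild, then $\Delta\hat\nu$ is the transform of a wild measure. Moreover, $\Delta\hat\nu(z)=M_h\hat\nu((h^j-1)z)$ for every $j\ge1$.*

*Proof.* Let $\nu=\int\nu_y\,dy$ be the ergodic decomposition under $K$. Almost every $\nu_y$ is wild. By (1), for every $j\geq 1$,
$$M_h\hat\nu((h^j-1)z)=M_h\langle R_{h^j}e_z,e_z\rangle=\|\Pi e_z\|^2=\int\hat\nu_y(z)^2\,dy .$$
This is the transform of the $K$-invariant probability measure $\int\nu_y*\nu_y\,dy$. To see that this measure vanishes on $\mathcal C$, it suffices to show that a wild measure vanishes on every coset of $\mathcal C$.

A coset $\gamma\mathcal C$ of positive mass has a finite $K$-orbit. A divisible group has no proper subgroup of finite index, so $K$ fixes the coset. Applying $-1\in K$ gives $\gamma^2\in\mathcal C$. Since $\gamma(z)=\gamma^2(z/2)$, we get $\gamma\in\mathcal C$. But $\mathcal C$ has mass zero. ∎

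**Lemma 7.** *Let $\phi$ be the transform of a wild measure and let $n\geq1$. If $P\in E[u]$ has degree at most $n$, and $p$ is its coefficient of $u^n$, then*
$$|M_u\phi(P(u))|^{2^n}\le\Delta^n\phi(p).$$

*Proof.* For $h\in K$, put $P_h(u)=(P(hu)-P(u))/u$. This is a polynomial of degree at most $n-1$, whose coefficient of $u^{n-1}$ is $(h^n-1)p$. Apply (3) to $v_u=e_{P(u)}$. Since $\phi$ is radial,
$$|M_u\phi(P(u))|^2\le M_hM_u\phi(P(hu)-P(u))=M_hM_u\phi(P_h(u)).$$
For $n=1$ the right side is $\Delta\phi(p)$. For $n>1$, Jensen's inequality and induction give
$$|M_u\phi(P(u))|^{2^n}\le M_h|M_u\phi(P_h(u))|^{2^{n-1}}\le M_h\,(\Delta^{n-1}\phi)((h^n-1)p).$$
By Lemma 6, the last expression equals $\Delta^n\phi(p)$. ∎

**Lemma 8.** *Let $\phi=\hat\nu$, where $\nu$ is a $K$-invariant ergodic probability measure, and let $r\in E$. Then, uniformly in $c\in K$,*
$$M_u\,\phi\big(r(u^n+u+c)\big)\longrightarrow\phi(r)^3\qquad(n\to\infty).$$

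*Proof.* Put $f=e_r$, $f'=f-\phi(r)$ and $w_n=M_u(R_uf\cdot R_{u^n}f')$. By ergodicity, $M_uR_uf=\phi(r)$. Hence
$$M_u\phi\big(r(u^n+u+c)\big)=\int e_{rc}\big(\phi(r)^2+w_n\big)\,d\nu=\phi(r)^3+\int e_{rc}w_n\,d\nu .$$
It suffices to prove that $\|w_n\|\to0$.

Let $n\ge2$ and $v_u=R_uf\cdot R_{u^n}f'$. By invariance of $\nu$,
$$\langle v_{hu},v_u\rangle=\int (R_hf\cdot\bar f)\;R_{u^{n-1}}(R_{h^n}f'\cdot\overline{f'})\,d\nu .$$
By (1) and ergodicity, the mean over $u$ is $\langle R_hf,f\rangle\langle R_{h^n}f',f'\rangle$. Let $\tau,\tau'$ be the spectral measures of $f,f'$ on $\widehat K$. Then (3) and (2) give
$$\|w_n\|^2\le\int\tau(\{\psi^{-n}\})\,d\tau'(\psi).$$
We have $\tau'(\{1\})=\|\Pi f'\|^2=0$. Since $K$ is divisible, $\widehat K$ is torsion-free, so the powers of any $\psi\ne1$ are distinct. Therefore
$$\sum_{n\ge2}\|w_n\|^2\le\tau(\widehat K)\,\tau'(\widehat K)\le1 .\qquad ∎$$

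### 2.3 Proof of Theorem 4

By ergodic decomposition we may assume that $\nu$ is ergodic. Put $\phi=\hat\nu$, and suppose that $\phi(r)\ne0$ for some positive $r\in E$. Let $\delta=|\phi(r)|^3/2$. By Lemma 8, we can fix $n\ge2$ such that
$$\big|M_u\phi\big(r(u^n+u+c)\big)\big|\ge\delta\qquad\text{for all }c\in K. \tag{4}$$

Let $I\subset(0,\infty)$ be an open interval about $1$ on which $|t-t^n|<1<t+t^n$, and let $t\in I\cap E$. There is $v\in\mathbb T$ with $|t+t^nv|=1$. Its real part lies in $E$, so $v\in K$. Choose $w\in K$ with $w^{n-1}=v$, and put
$$\rho=tw,\qquad c=-(\rho^n+\rho)=-w(t+t^nv)\in K .$$
Then $u^n+u+c=(u-\rho)S(u)$, with $S\in E[u]$ monic of degree $n-1$. Reflect the root $\rho$ in the unit circle, by setting
$$P(u)=r(1-\bar\rho u)S(u).$$

For $|u|=1$ we have $|1-\bar\rho u|=|u-\rho|$. Since $\phi$ is radial, $\phi(P(u))=\phi(r(u^n+u+c))$ for all $u\in K$. The leading coefficient of $P$ has modulus $rt$. So Lemma 7 and (4) give
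$$\Delta^n\phi(rt)\ge\delta^{2^n}\qquad\text{for all }t\in I\cap E.$$

By Lemma 6, $\Delta^n\phi$ is the transform of a wild measure. We have shown that it is at least $\delta^{2^n}$ at every point of $E$ in the open annulus $\{z:|z|/r\in I\}$. This contradicts Lemma 5. ∎

**Corollary 9.** *Let $\phi$ be a radial positive definite function on an admissible field $E$, and write $\phi=\hat\sigma$. There is a positive measure $m$ on $[0,\infty)$, of mass at most $\phi(0)$, such that $\Phi(r)=\int J_0(rt)\,dm(t)$ satisfies*
$$\widehat{\sigma|_{\mathcal C}}(z)=\Phi(|z|)\quad(z\in E),\qquad \phi(z)=\Phi(|z|)\quad(z\in E\setminus\{0\}).$$

*Proof.* By uniqueness of Fourier transforms, $\sigma$ is $K$-invariant. So are its restrictions to $\mathcal C$ and to the complement of $\mathcal C$. By Theorem 4, the transform of the second restriction vanishes away from $0$.

The transform of the first has the form $\int e^{i\operatorname{Re}(\bar\xi z)}d\tau(\xi)$, where $\tau$ is a positive measure on $\mathbb C$ of mass at most $\phi(0)$. This expression is continuous on $\mathbb C$ and radial on $E$, hence radial on $\mathbb C$. Averaging over rotations shows that it equals $\int J_0(|\xi||z|)\,d\tau(\xi)$. Let $m$ be the image of $\tau$ under $\xi\mapsto|\xi|$. ∎

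*Proof of Theorem 3.* Apply Corollary 9 to the restriction of $\phi$ to each admissible field. The resulting functions $\Phi$ are continuous and agree with $\phi$ at the positive rationals, so they all coincide. Every point of $\mathbb C$ lies in some admissible field. ∎

## 3. Proof of Theorem 2

The group of orientation-preserving isometries of the plane is solvable. As a discrete group it therefore has a right-invariant mean $\mathfrak m$. Choose a colour class $Y$ with $\delta=\mathfrak m_g1_Y(g(0))>0$. By invariance, $\mathfrak m_g1_Y(g(x))=\delta$ for every $x$. The kernel
$$\mathfrak m_g\big[(1_Y(g(x))-\delta)(1_Y(g(y))-\delta)\big]$$
is positive semidefinite and depends only on $|x-y|$. By Theorem 3, there is a finite positive measure $m$ such that
$$\mathfrak m_g\big[1_Y(g(0))\,1_Y(g(r))\big]=\delta^2+\int J_0(rt)\,dm(t)\qquad(r>0).$$
The integral tends to $m(\{0\})\geq 0$ as $r\to\infty$, and to $m([0,\infty))\geq 0$ as $r\to0$. So the left side is positive for all large and all small $r$. For each such $r$, the class $Y$ contains two points at distance $r$.

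It follows that $\chi_D$ is infinite if $\inf D=0$ or $\sup D=\infty$. Conversely, suppose that $D\subset[a,b]$ with $a>0$. Tile the plane by half-open squares of side $a/2$. Colour each square by its pair of indices modulo $N$, where $(N-1)a/2>b$. This shows that $\chi_D\le N^2$. ∎

## 4. Isosceles triangles in measurable colourings

Say that a Borel function $s:\mathbb C\to\{\pm1\}$ *almost avoids* a triangle $T$ if $x+uT$ is non-monochromatic for almost every $(x,u)\in\mathbb C\times\mathbb T$.

**Proposition 10.** *Let $r>0$, and let $\Lambda\subset\mathbb T\setminus\{1\}$ be finite and nonempty. Suppose that a Borel function $s:\mathbb C\to\{\pm1\}$ almost avoids $\{0,r,r\lambda\}$ for every $\lambda\in\Lambda$. Then there is an integer $n$ such that $\lambda^n=-1$ for all $\lambda\in\Lambda$.*

The idea is that, on a circle of radius $r$ centred on the boundary between the colours, rotation by $\lambda$ should exchange the colours. A measurable set need not have a usable boundary, so Step 1 below finds approximate boundary points. The colourings of the circles about these points may have weak limit zero. Step 3 handles that possibility using the circles centred on those circles.

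*Proof.* Rescale so that $r=1$, and suppose that there is no such $n$. Comparing Fourier coefficients gives:

$(*)$ *If $v\in L^2(\mathbb T)$ satisfies $v(\lambda w)=-v(w)$ almost everywhere for every $\lambda\in\Lambda$, then $v=0$.*

Put $A(x)=\int_{\mathbb T}s(x+w)\,dw$. Call $x$ *good* if $\{x,x+w,x+\lambda w\}$ is non-monochromatic for all $\lambda\in\Lambda$ and almost all $w\in\mathbb T$. Almost every $x$ is good. For good $x$, the sum $s(x+w)+s(x+\lambda w)$ is almost always $0$ or $-2s(x)$. Hence, for every $\lambda\in\Lambda$,
$$\int_{\mathbb T}|s(x+w)+s(x+\lambda w)|\,dw=-2s(x)A(x)=2|A(x)|. \tag{5}$$

**Step 1: $|A|$ has essential infimum zero on some disc.**

The function $s$ is not almost everywhere constant. Choose an open disc $B$ on which it is not almost everywhere constant, and suppose that $|A|\ge c>0$ almost everywhere on $B$. By (5), $s=-\operatorname{sign}A$ almost everywhere on $B$. So for each $h\in\mathbb C$ and almost every $x\in B\cap(B-h)$,
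$$|s(x+h)-s(x)|\le\frac{|A(x+h)-A(x)|^2}{2c^2}. \tag{6}$$

Let $s_0\in L^2(\mathbb C)$ equal $s$ within distance $2$ of $B$, and vanish elsewhere. Its circular average $A_0(x)=\int s_0(x+w)\,dw$ agrees with $A$ on $B$. By Plancherel's theorem, with the unitary Fourier transform on $\mathbb R^2$,
$$\frac{\|A_0(\cdot+h)-A_0\|_2^2}{|h|}=\int|\hat s_0(\xi)|^2\,J_0(|\xi|)^2\,\frac{|e^{ih\cdot\xi}-1|^2}{|h|}\,d\xi .$$
The last fraction is at most $2|\xi|$, and it tends to $0$ as $h\to0$ for each fixed $\xi$. Also, $tJ_0(t)^2$ is bounded on $[0,\infty)$. By dominated convergence, the integral tends to $0$.

Now (6) gives
$$\int_{B\cap(B-h)}|s(x+h)-s(x)|\,dx=o(|h|).$$
So the distributional gradient of $s$ vanishes on $B$, and $s$ is almost everywhere constant there. This contradiction completes Step 1. (This is the usual argument that an integer-valued $H^{1/2}$ function is constant; compare [1].)

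**Step 2: weak convergence on circles.**

By Fubini's theorem, almost every $x$ has the property that $x+u$ is good for almost every $u\in\mathbb T$. By Step 1, we can choose good points $x_k\in B$ with this property such that $A(x_k)\to0$. Passing to a subsequence, we may assume that $x_k$ converges to a point $x_\infty$.

By (5), every weak limit point in $L^2(\mathbb T)$ of the functions $u\mapsto s(x_k+u)$ satisfies the hypothesis of $(*)$. Hence
$$s(x_k+\cdot)\longrightarrow0\quad\text{weakly in }L^2(\mathbb T). \tag{7}$$

**Step 3: strong convergence on sums of two circles.**

If $u,w$ are independent and uniform on $\mathbb T$, the law of $u+w$ is absolutely continuous, because the Jacobian of $(u,w)\mapsto u+w$ vanishes only when $u=\pm w$. Translation is continuous in $L^1_{\rm loc}(\mathbb C)$, and $s$ is bounded. It follows that
$$s(x_k+u+w)\longrightarrow s(x_\infty+u+w)\quad\text{in }L^1(\mathbb T^2). \tag{8}$$
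Integrating over $w$ shows that $A(x_k+\cdot)\to A(x_\infty+\cdot)$ in $L^1(\mathbb T)$. These functions are bounded by $1$, so they also converge in $L^2(\mathbb T)$.

Apply (5) at the points $x_k+u$, and integrate over $u$:
$$\iint|s(x_k+u+w)+s(x_k+u+\lambda w)|\,dw\,du=-2\int s(x_k+u)A(x_k+u)\,du .$$
The right side tends to $0$, by (7) and the strong convergence of $A(x_k+\cdot)$. By (8), we conclude that for every $\lambda\in\Lambda$,
$$s(x_\infty+u+\lambda w)=-s(x_\infty+u+w)\qquad\text{for almost every }(u,w).$$
So for almost every $u$, the function $v(w)=s(x_\infty+u+w)$ satisfies the hypothesis of $(*)$. But $|v|=1$, a contradiction. ∎

## 5. Proof of Theorem 1

Suppose that the theorem fails for some colouring. Then there is a family $\mathcal T$, consisting of one non-equilateral triangle or of two equilateral triangles of different sizes, such that no translated and rotated copy of a member of $\mathcal T$ is monochromatic. Choose an admissible field $E$ containing the vertices of the members of $\mathcal T$.

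### 5.1 An invariant random colouring

Let $G$ be the group of maps $z\mapsto uz+x$, with $u\in K$ and $x\in E$. Let $\Omega\subset\{\pm1\}^E$ be the set of colourings in which no $G$-image of a member of $\mathcal T$ is monochromatic. This set is nonempty, compact and $G$-invariant. Since $G$ is solvable, hence amenable, $\Omega$ carries a $G$-invariant probability measure $\mu$.

The function $\phi(z)=\int\omega(0)\omega(z)\,d\mu(\omega)$ is radial and positive definite on $E$, with $\phi(0)=1$. Let $\sigma$, $m$ and $\Phi$ be as in Corollary 9. For $y_1,y_2,y_3\in[-1,1]$, put
$$W(y_1,y_2,y_3)=\prod_j\frac{1+y_j}2+\prod_j\frac{1-y_j}2=\frac{1+y_1y_2+y_2y_3+y_3y_1}4 .$$
On $\{\pm1\}^3$, this is the indicator that the three values agree. So a triangle in $E$ with sides $r_1,r_2,r_3$ is monochromatic with probability
$$\tfrac14\big(1+\Phi(r_1)+\Phi(r_2)+\Phi(r_3)\big). \tag{9}$$

Applying (9) to equilateral triangles shows that $\Phi(r)\ge-1/3$ for all positive $r\in E$. For the members of $\mathcal T$, the probability (9) is zero. Hence $\Phi=-1/3$ at each of their side lengths. In either case, there are $0<a<b$ in $E$ with
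$$\Phi(a)=\Phi(b)=-\tfrac13. \tag{10}$$
This is an averaged form of the reduction to equilateral triangles in [10]. We show that (10) is impossible.

### 5.2 The case $b\ge2a$

Here a Bessel function estimate suffices, as in [18]. The absolute values of the successive extrema of $J_0$ decrease, since $(J_0^2+J_0'^2)'=-2J_0'^2/t$. We use the following tabulated facts [15, Chapter 9]:

* the first local minimum is $-0.4027\ldots$, at $3.83\ldots$;
* the second local minimum is $-0.2497\ldots$, at $10.17\ldots$;
* the second positive zero is $5.52\ldots$, and $J_0(2.8)=-0.185\ldots$.

Thus $J_0\ge-0.41$ on $[0,\infty)$, and $J_0\ge-0.25$ outside the open interval $(2.8,5.6)$. If $b\ge2a$, that interval cannot contain both $at$ and $bt$. So $J_0(at)+J_0(bt)\ge-0.66$ for all $t\ge0$. Since $m$ has mass at most $1$,
$$\Phi(a)+\Phi(b)\ge-0.66>-\tfrac23,$$
contradicting (10).

### 5.3 A measurable colouring

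The next lemma follows the transfer method of [16].

**Lemma 11.** *Assume (10). Given finitely many triangles whose side lengths all lie in $\{a,b\}$, there is a Borel function $s:\mathbb C\to\{\pm1\}$ that almost avoids each of them.*

*Proof.* Translations give a unitary representation $(U_z)_{z\in E}$ on $L^2(\mu)$. For $f(\omega)=\omega(0)$ we have $U_zf(\omega)=\omega(z)$, so the spectral measure of $f$ is $\sigma$. Let
$$H=\{v\in L^2(\mu):\|U_zv-v\|\to0\text{ as }|z|\to0,\ z\in E\}.$$
By (B), $H$ is the spectral subspace corresponding to $\mathcal C$. The orthogonal projection $g$ of $f$ onto $H$ therefore has spectral measure $\sigma|_{\mathcal C}$. By Corollary 9, $\langle U_zg,g\rangle=\Phi(|z|)$ for all $z\in E$.

Let $\kappa:\mathbb C\to[-1,1]$ be the nearest-point map. It is $1$-Lipschitz and fixes $\pm1$. So $\kappa\circ g\in H$ and $\|f-\kappa\circ g\|\le\|f-g\|$. As $g$ is the unique nearest point of $H$ to $f$, we get $g=\kappa\circ g$. Thus we may take $g$ to be a Borel function with values in $[-1,1]$.

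The map $z\mapsto U_zg$ is uniformly continuous on $E$. It extends to a uniformly continuous map $z\mapsto g_z$ from $\mathbb C$ to $L^2(\mu)$, and
$$\int g_xg_y\,d\mu=\Phi(|x-y|)\qquad(x,y\in\mathbb C).$$
By rounding to fine rational grids, choose Borel maps $\pi_k:\mathbb C\to E$ with $\|g_{\pi_k(z)}-g_z\|\le2^{-k}$ for all $z$. Put
$$\Gamma_\omega(z)=\limsup_{k\to\infty}\,(U_{\pi_k(z)}g)(\omega)\in[-1,1].$$
This is jointly Borel in $(z,\omega)$. For each fixed $z$, it equals $g_z(\omega)$ almost surely.

Let $\{t_1,t_2,t_3\}$ be one of the given triangles. For every $(x,u)\in\mathbb C\times\mathbb T$, equation (10) gives
$$\int W\big(\Gamma_\omega(x+ut_1),\Gamma_\omega(x+ut_2),\Gamma_\omega(x+ut_3)\big)\,d\mu(\omega)=0 .$$
The integrand is nonnegative. By Tonelli's theorem, we can fix $\omega$ such that, for each of the given triangles, it vanishes for almost every $(x,u)$.

The product formula for $W$ shows that when $W=0$, one argument equals $1$ and another equals $-1$. So we may take $s=1$ where $\Gamma_\omega\ge0$, and $s=-1$ elsewhere. ∎

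### 5.4 The case $a<b<2a$

Choose $\lambda,\lambda'\in\mathbb T$ with $|1-\lambda|=a/b$ and $|1-\lambda'|=b/a$. All sides of the four triangles
$$\{0,b,be^{i\pi/3}\},\qquad\{0,b,b\lambda\},\qquad\{0,a,ae^{i\pi/3}\},\qquad\{0,a,a\lambda'\}$$
have length $a$ or $b$. By Lemma 11, one Borel colouring almost avoids all four.

Apply Proposition 10 with $r=b$ and $\Lambda=\{e^{i\pi/3},\lambda\}$. It gives an integer $n$ with $e^{in\pi/3}=\lambda^n=-1$. Then $n\equiv3\pmod 6$, so $n$ is odd and $(-\lambda)^n=1$. Thus $\zeta=-\lambda$ is a root of unity of some odd order $q$. The same argument with $r=a$ shows that $\zeta'=-\lambda'$ is a root of unity.

Since $|1+\zeta|=a/b$ and $|1+\zeta'|=b/a$, we have
$$(2+\zeta+\zeta^{-1})(2+\zeta'+\zeta'^{-1})=1 .$$
The integer $(q-1)/2$ is coprime to $q$. So some automorphism of $\overline{\mathbb Q}$ sends $\zeta$ to $e^{i\pi(q-1)/q}=-e^{-i\pi/q}$. It sends $\zeta'$ to a root of unity, so it sends the second factor into $[0,4]$. Therefore
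$$\tfrac12\le|1-e^{-i\pi/q}|<\frac\pi q ,$$
and $q\in\{1,3,5\}$.

For these orders, the possible values of $|1+\zeta|$ are $2$, $1$ and $(\sqrt5\pm1)/2$. As $a/b<1$, this forces
$$\frac ba=\frac{1+\sqrt5}2 .$$

Finally, take a regular pentagon of side $a$ with vertices in $E$. Its diagonals have length $b$. By (9) and (10), each of the ten triangles formed by its vertices is monochromatic with $\mu$-probability zero. But in every two-colouring, three of the five vertices have the same colour. This contradiction proves Theorem 1. ∎

By compactness, for each non-equilateral triangle $T$ there is a *finite* planar set whose every two-colouring contains a monochromatic copy of $T$. Our proof gives no bound on its size.
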